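# Topologically equivalent generalized curves have topologically equivalent resolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rosas proved Zariski's equisingularity theorem for a single nodal separator. He deduced that topologically equivalent generalized curves admit an equivalence extending to the nodes of their resolutions. We prove that they admit one extending to the whole exceptional divisor, with no genericity, rigidity or linearizability hypothesis. Consequently all real Camacho–Sad indices, and the topological conjugacy classes of all projective holonomy representations, are topological invariants. We also extend Rosas's equisingularity theorem to arbitrary families of branches and nodal separators.

## 1. Results

Let $\mathcal F$ be a germ of singular holomorphic foliation at $(\mathbb C^2,0)$. A *topological equivalence* is an orientation preserving germ of homeomorphism taking leaves to leaves.

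The *resolution* $\pi:(M,E)\to(\mathbb C^2,0)$ is the minimal composition of blow-ups after which all singularities are reduced, and the non-invariant (*dicritical*) components of $E$ are pairwise disjoint and everywhere transverse to the foliation. We call $\mathcal F$ a *generalized curve* if no saddle-node appears. A singular point with eigenvalue ratio $\lambda$ is then *hyperbolic* ($\lambda\notin\mathbb R$), a *saddle* ($\lambda<0$), or a *node* ($\lambda>0$ irrational). A *nodal separator* is a germ which, after blow-ups, has the form $\{|y|=|x|^\lambda\}$ with $\lambda>0$ irrational.

### Previously known results

* Rosas [R2] proved that two nodal separators are equisingular if and only if an ambient homeomorphism matches them and their Levi foliations.
* Building on [R1], he deduced that equivalent generalized curves admit an equivalence which extends near the linearizable or resonant non-corner singularities and near the nodal corners. In particular, the eigenvalues of nodes are topological invariants.
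* Marín and Mattei [MM3, MM4], and then Marín, Mattei and Salem [MMS1, Theorem A], obtained extension to all of $E$ under generic hypotheses; see the survey [MMS2]. Their hypotheses are a combinatorial condition (TC) and a condition (TR) requiring topologically rigid holonomy groups. Rigidity makes the equivalence transversely conformal, and they obtain analytic invariants as well.

### New results

**Theorem A.** *Let $\mathcal F$ be any non-reduced generalized curve, dicritical or not, and let $\mathcal F'$ be topologically equivalent to $\mathcal F$. Then some topological equivalence between them lifts to a homeomorphism $k$ from a neighbourhood of $E$ onto a neighbourhood of $E'$. Moreover:*

1. *$k$ sends hyperbolic points to hyperbolic points. It sends every saddle and every node to a singular point with the same eigenvalue.*
2. *For every invariant component $D$ of $E$, $k$ induces a topological conjugacy between the holonomy representations of $D$ and $k(D)$.*

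This contains the extension theorem of [R2], and removes (TC) and (TR) from the topological extension statement of [MMS1]. Part 2 answers, for all generalized curves, the question of Cerveau and Sad [CeS] in the topological form stated in [R1].

The invariance statements are sharp. By Paul's classification of logarithmic foliations [P], non-real eigenvalues are not topological invariants, so the conjugacies in part 2 cannot in general be holomorphic.

For a branch or nodal separator $S$, let $\mathcal N(S)$ be the set of points equal or infinitely near to $0$ that lie on $S$. Two families $(S_i)$ and $(S_i')$ are *equisingular* if there is a bijection $\bigcup\mathcal N(S_i)\to\bigcup\mathcal N(S'_i)$ that preserves order and proximity and sends each $\mathcal N(S_i)$ onto $\mathcal N(S_i')$.

**Theorem B.** *Let $(S_i)$ and $(S_i')$ be families of branches and nodal separators. Suppose that an orientation preserving germ of homeomorphism maps each $S_i$ onto $S_i'$, preserving the Levi foliations. Then the families are equisingular. The converse holds for finite families in which the sets $\mathcal N(S_i)$ are pairwise distinct.*

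Rosas's theorem is the case of one nodal separator, and Zariski's is the case of none.

### Method

We follow the strategy of [MM3]: pass to the universal cover of the complement of the separatrices, and propagate a transverse conjugacy from a separatrix along the divisor. Without rigidity this conjugacy is only continuous, and it may spiral arbitrarily fast. The main new step, Lemma 4, carries such a conjugacy across any saddle, including a non-linearizable one.

## 2. Setting

Let $h$ be an equivalence from $\mathcal F$ to $\mathcal F'$. Primes denote objects attached to $\mathcal F'$. Complex conjugation lifts to resolutions and fixes real eigenvalues, so we may assume that $h$ preserves the orientation of the leaves.

### 2.1. The curve $C$

By [CLS], $\mathcal F'$ is a generalized curve and $h$ maps separatrices to separatrices. Let $n\ge2$ bound, for both foliations, the number of *isolated* separatrices, meaning those that do not meet a dicritical component.

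Choose a finite union $C$ of separatrices such that $C$ and $C'=h(C)$ contain all isolated separatrices and have more than $n$ branches through each dicritical component. Then $\pi$ and $\pi'$ are the minimal embedded resolutions of $C$ and $C'$ (see [CLS] and [MMS2, §1.2]). Indeed, a $(-1)$-curve meeting at most two other components would be invariant, with at most two singular points. It could be contracted to a regular or reduced point, contradicting the minimality of $\pi$.

Put $\mathcal D=\pi^{-1}(C)$. Its non-exceptional components are called *branches*. The *valence* of a component is the number of components it meets. The singular points of the lifted foliation are exactly the crossings of two invariant components. A component is dicritical if and only if it meets more than $n$ branches.

The next lemma is a form of the separatrix theorem of [ORV].

**Lemma 1.** *Delete the dicritical vertices and the nodal edges from the dual tree of $\mathcal D$. Each remaining subtree contains a branch.*

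*Proof.* Suppose that a subtree contains only exceptional components. The two Camacho–Sad indices at a crossing are reciprocal. Hence there are numbers $r_D\neq0$ such that, for adjacent $D,D_1$ in the subtree, the index of $D$ at $D\cap D_1$ is $-r_{D_1}/r_D$. The other singular points of $D$ are nodes, whose indices have a sum $a_D\ge0$. The index formula [CS] gives
$$(D\cdot D-a_D)\,r_D+\sum_{D_1} r_{D_1}=0 .$$
This is impossible, because the intersection matrix is negative definite. ∎

### 2.2. Boxes, blocks and walls

At each crossing choose a small *box* $\{|x|\le1,\ |y|\le1\}$ in which $\mathcal D=\{xy=0\}$. At a singular point the foliation is generated by
$$x\partial_x+y\,(\lambda+c(x,y))\,\partial_y,\qquad c(0,0)=0 .$$
By Poincaré's theorem we take $c=0$ unless $\lambda<0$. At a saddle we require $|c|\le|\lambda|/20$, and the same after exchanging $x$ and $y$. At a crossing with a dicritical component $\{x=0\}$, we take the foliation to be $dy=0$.

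For an exceptional component $D$, let $D^\circ$ be $D$ minus the interiors of the boxes. The *block* $N_D$ is a thin disc bundle over $D^\circ$. Where $D=\{y=0\}$, it meets the box along the *wall* $\{|x|=1,\ |y|\le\frac12\}$, with fibres $x=\text{const}$. The *core* of this wall is the circle $y=0$. The fibres are transverse to the leaves if $D$ is invariant, and lie in leaves if $D$ is dicritical.

For a branch $D$, let $D^\circ$ be its boundary circle in its box, and let $N_D$ be just the wall over that circle.

Let $N$ be the union of the boxes and blocks, put $X=N\setminus\mathcal D$, and let $\tilde X$ be the universal cover of $X$. We choose $N$ so small that $h(\pi(N))$ lies in the interior of $\pi'(N')$. Thus $h$ induces a map $X\to X'$.

Fix an equation $f$ of $C$. The *size* of a point of $X$ or $\tilde X$ is $|f\circ\pi|$, and the size of a path is the maximum along it. A *modulus* is a nondecreasing function $\omega$ with $\omega(\varepsilon)\to0$ as $\varepsilon\to0$. By compactness, $h$ changes sizes at most by a modulus. So does holonomy along paths of bounded length in $D^\circ$.

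In a lifted box we use the coordinates
$$x=e^{2\pi iu},\qquad y=e^{2\pi iv},\qquad u=s+ia,\qquad v=t+ib,\qquad a,b\ge0,$$
on which $\mathbb Z^2$ acts by translations.

At saddles and hyperbolic points we define a real vector field $\xi$, tangent to the leaves and smooth on the box.

* At a saddle, put $\dot u=i$.
* At a hyperbolic point, put $\dot u=\mu$, where $\operatorname{Im}\mu=1$ and $\operatorname{Im}(\lambda\mu)=-1$.

In both cases $\dot a=1$, and $\dot b$ lies between two negative constants.

### 2.3. The marking

We use the Marking Theorem of Marín and Mattei ([MM2, Theorem A], as stated in the introduction of [MM3]). It gives a germ of homeomorphism $g$ with $g(C)=C'$, homotopic to $h$ on the complement of $C$. This germ lifts to a homeomorphism between neighbourhoods of $\mathcal D$ and $\mathcal D'$ that is holomorphic near the crossings. It need not preserve the foliations. By counting branches, it matches the dicritical components.

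We normalize $g$ as follows. Near a crossing it has the form $(xe^{p},ye^{q})$. Cutting off $p,q$ and rescaling radially, we make it the identity in the box coordinates, by an isotopy respecting the divisors.

On a block write $g=(g_1,g_2)(z,y)$ in unitary trivializations. Off the divisors, and relative to the walls, it is homotopic to the bundle map $(g_1(z,0),e(z)y)$. Here $e(z)=g_2(z,y_0)/|g_2(z,y_0)|$ for a small $y_0>0$.

We thus obtain a homeomorphism $g:N\to N'$ which is the identity in the box coordinates, is a bundle map on the blocks, and is homotopic to $h$ as a map $X\to X'$. Fix lifts $\tilde g,\tilde h:\tilde X\to\tilde X'$ that are equivariant for the same isomorphism of deck groups.

### 2.4. The pieces of $X$

We recall the standard Seifert decomposition of $X$; see [MM2, §3] and [MMS2, §1.1].

A *dead chain* is a maximal chain of exceptional components of valence at most two, one of which has valence one. It is attached to a component of valence at least three, which is invariant by Lemma 1. The part of $X$ formed by its blocks and boxes has the homotopy type of a solid torus. The meridian has degree $m\geq2$ over the attaching circle, because all self-intersections in the chain are at most $-2$.

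**(D)** *In the attaching wall, the leaves near the core are closed, have degree $m$, and are null-homotopic in $X$.*

Indeed, the last block lies over a disc, so its leaves near $\mathcal D$ are discs. A non-degenerate reduced singularity with periodic holonomy is a linearizable rational saddle [MaMo], and its leaves near the axes are annuli joining the two walls. By induction along the chain, the leaves in the attaching wall bound discs. They are simple closed curves on tori, hence meridians.

A *large piece* of $X$ consists of the block of a component $D$ of valence $\ell+1\ge3$, together with the blocks and boxes of its dead chains. Its fundamental group is a central extension, by the infinite cyclic fibre group, of
$$G_D=\mathbb Z/m_1*\dots*\mathbb Z/m_\ell,\qquad 2\le m_i\le\infty .$$
The finite $m_i$ come from the dead chains, and $\mathbb Z/\infty$ means $\mathbb Z$.

The remaining boxes and exceptional blocks are *product pieces*, with group $\mathbb Z^2$. The pieces and the walls between them are $\pi_1$-injective in $X$. So $\tilde X$ is a tree of lifted pieces glued along lifted walls.

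**(P)** *The stabilizer $\mathbb Z^2$ of a lift of the box of a branch stabilizes no other lift of that box.*

Otherwise it would stabilize two distinct walls of a lifted large piece lying between the two boxes. The base orbifold of a large piece is hyperbolic: the case $\ell=2$, $m_1=m_2=2$ cannot occur, since multiplicities of exceptional fibres in $S^3$ are coprime. Hence the common stabilizer of two walls is only the fibre group.

## 3. A separation lemma

Statements of the following kind go back to the incompressibility theorem of [MM1]; see also [MM4] and [T]. We prove directly the version we need, which holds for every generalized curve.

**Lemma 2.** *Let $D$ be an invariant component not in a dead chain, and let $H\subset\tilde X$ be a lift of a punctured fibre of $N_D$. Every leafwise path of sufficiently small size with both ends in $H$ is closed.*

*Proof.* Let $\alpha$ be such a path, of size $\varepsilon$. It never reaches a dicritical block, because $y$ is constant along leaves in the adjacent boxes. So we consider only the pieces along the connected component of the invariant part of $\mathcal D$ that contains $D$.

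By Lemma 1, this finite tree of pieces can be rooted at the box of a branch. Every other piece has one *root wall*. Walls leading to adjacent pieces away from the root are called *far walls*.

Given a leafwise path with both ends on a lifted wall $P$, a *shortcut* is a leafwise path in $P$ with the same ends. Below, $\omega$ denotes a modulus independent of the paths, with $\omega(\eta)\ge\eta$.

**Step 1: product pieces.** *A leafwise path of small size $\eta$ in a lifted product piece, with both ends on one wall, has a shortcut of size at most $\omega(\eta)$.*

In an annular block, lift along the leaves a deformation retraction onto the boundary circle. In a linear box, including the case $dy=0$, the leaves lie in affine lines in $(u,v)$, and we take the segment joining the ends. In a saddle box, push the path to the wall $a=0$ along $-\xi$. A point with coordinates $a,b$ arrives with $b$-coordinate at least $b+|\lambda|a/2$.

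This also disposes of the dead chains. A leafwise path in the last block of a chain lies in a disc whose boundary is a leaf of the wall. Working back along the chain, we can replace each excursion into it by a homotopic leafwise path in the attaching wall. The sizes change by one fixed modulus. We therefore assume that $\alpha$ does not enter the dead chains beyond their attaching walls. After a leafwise perturbation, it meets the walls between pieces finitely many times.

**Step 2: large pieces.** *Let $\beta$ be a leafwise path in the lifted block of a large piece, with both ends on a root or far wall $P$. Suppose that its size is below a fixed small constant. Suppose also that its size is at most $\eta$ outside some subpaths contained in far walls other than $P$. Then, for small $\eta$, it has a shortcut of size at most $\omega(\eta)$.*

Let $D_0$ be the component carrying the block. Let $\Gamma\subset D_0^\circ$ consist of a point $o$, the $\ell\geq 2$ non-root boundary circles, and arcs joining $o$ to them. The surface $D_0^\circ$ deformation retracts onto $\Gamma$. The root circle goes to the product $\gamma_1\cdots\gamma_\ell$ of the corresponding loops.

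The lifted block is a half-plane bundle over the Galois cover of $D_0^\circ$ with group $G_{D_0}$. The preimage $\hat\Gamma$ of $\Gamma$ consists of pairwise disjoint lines (for the far walls) and $m_i$-fold circles (for the dead chains), joined by arcs through the lifts of $o$. Collapsing the lines and circles gives the Bass–Serre tree of $G_{D_0}$.

A closed edge path in $\hat\Gamma$ therefore reduces to a point by deleting backtracks and full circles. By (D), this gives:

$(*)$ A sufficiently small leafwise path over a closed path in $\hat\Gamma$ is closed.

Retract $\beta$ along the leaves to a path $\beta_1$ over $\hat\Gamma$. The subpaths in far walls do not move. By $(*)$, a point of $\beta_1$ is determined by its projection to $\hat\Gamma$.

Suppose first that $P$ is a far wall, over a line $L$. The projection of $\beta_1$ covers the segment of $L$ between its ends, and the points of $\beta_1$ over this segment form a shortcut. None of these points belongs to the excepted subpaths, which lie over other lines. This gives the bound.

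Suppose next that $P$ is a root wall. Its base line retracts onto a lift of the bi-infinite word $\cdots\gamma_1\cdots\gamma_\ell\gamma_1\cdots\gamma_\ell\cdots$. This word is reduced, since $\ell\ge2$ and $m_i\ge2$. So each of the successive lifts $o_j$ of $o$ on this path separates its past from its future.

Hence $\beta_1$ passes over every $o_j$ between its ends, at a point $z_j$. This point is not in a far wall, so its size is at most $\omega(\eta)$. Consecutive $o_j$ are joined by subpaths of bounded length. By $(*)$, the leafwise lift of such a subpath starting at $z_j$ ends at $z_{j+1}$. The same applies to the initial and final subpaths. Concatenating these lifts and undoing the retraction gives the shortcut, with a fixed larger modulus.

**Step 3: induction.** For each wall $W$ between two pieces we define numbers $\varepsilon_W^+$ and $\varepsilon_W^-$.

* If the piece on the root side of $W$ is the root, put $\varepsilon_W^+=\omega(\varepsilon)$. Otherwise put $\varepsilon^+_W=\omega(\varepsilon^+_{W_1})$, where $W_1$ is the root wall of that piece.
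* If the piece on the far side of $W$ is a product piece with a far wall $W_2$, put $\varepsilon_W^-=\omega(\varepsilon^-_{W_2})$. Otherwise put $\varepsilon_W^-=\omega(\varepsilon_W^+)$.

Both recursions terminate. So these finitely many numbers tend to $0$ with $\varepsilon$.

An *excursion* is a subpath of $\alpha$ with both ends on a lift of $W$ that otherwise avoids this lift. We claim that it has a shortcut of size at most $\varepsilon^+_W$ if it starts on the root side, and at most $\varepsilon_W^-$ if it starts on the far side.

We induct on the number of wall crossings. The excursion enters a lifted piece $V$. Whenever it leaves $V$ through another wall, it returns through that same wall, because the pieces form a tree. Replace these shorter excursions by their shortcuts.

If $V$ is a product piece, Step 1 gives the claim. If $V$ is large with root wall $W_0$, apply Step 2 with $\eta=\varepsilon^+_{W_0}$. The sizes of the shortcuts in the far walls do not enter that estimate. This proves the claim.

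Finally, replace by shortcuts all excursions of $\alpha$ out of the lifted piece containing $H$. If this piece is large, retract onto $\hat\Gamma$ and apply $(*)$. Otherwise retract or shortcut the path into a wall, where the leaves are graphs over the base line. In both cases the two ends coincide. ∎

## 4. Crossing a singular point

Consider two boxes at singular points, with eigenvalues $\lambda,\lambda'$. Let $W,W'$ be their walls $|x|=1$.

A *wall map* is a germ, along the core, of a homeomorphism $k:W\to W'$ that preserves $x$, the core and the leaves, and induces the identity of $\pi_1(W\setminus\mathcal D)=\mathbb Z^2$. It has lifts that preserve $u$ and commute with $\mathbb Z^2$. Wall maps on $|y|=1$ are defined symmetrically.

A *box map* is a germ, along $\{xy=0\}$, of a homeomorphism between the boxes that preserves each axis and the leaves, and restricts to a wall map on both walls.

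**Lemma 3.** *If a wall map exists, then either $\lambda$ and $\lambda'$ are both non-real, or $\lambda=\lambda'$.*

*Proof.* Follow the leaf in the lifted wall from $(0,v)$ to $(1,F(v))$. Then $F(v+1)=F(v)+1$, and $F(v)-v\to\lambda$ as $\operatorname{Im}v\to\infty$. On $u=0$, the lifted wall map is a homeomorphism $\Phi$ satisfying
$$\Phi(v+1)=\Phi(v)+1,\qquad \Phi\circ F=F'\circ\Phi .$$
For each $j\ge1$, pass to the coordinate $e^{2\pi iv/j}$. We get an orientation preserving topological conjugacy between holomorphic germs with multipliers $e^{2\pi i\lambda/j}$ and $e^{2\pi i\lambda'/j}$.

Being attracting or repelling is a topological property, so $\lambda$ is real if and only if $\lambda'$ is. Naishul's theorem [N] says that such a conjugacy preserves multipliers of modulus one. So in the real case $\lambda-\lambda'\in j\mathbb Z$ for every $j$. ∎

**Lemma 4.** *At a saddle or a hyperbolic point, every wall map $k:W\to W'$ extends to a box map. Given a lift of $k$ preserving $u$, the extension can be chosen so that its lift preserves $v$ on the second wall.*

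*Proof.* Write $\xi^a$ for the flow of $\xi$. Each point near the axes, but not on them, is uniquely of the form
$$\xi^a(w),\qquad w\in W\setminus\mathcal D,\qquad 0\le a\le A(w),$$
where $A(w)$ is the time needed to reach the second wall. We have $A(w)\to\infty$ exactly when $w$ tends to the core. The map $\delta(w)=\xi^{A(w)}(w)$ is a leaf preserving homeomorphism between punctured neighbourhoods of the two cores.

We first construct an isotopy $k_\tau$, $0\le\tau\le1$, of germs at the core of homeomorphisms $W\setminus\mathcal D\to W'\setminus\mathcal D'$, with the following properties.

* We have $k_0=k$, and each path $\tau\mapsto k_\tau(w)$ lies in a leaf.
* As a point tends to the core, so do its images under $k_\tau$ and $k_\tau^{-1}$, uniformly in $\tau$.
* The lift of $\delta'\circ k_1\circ\delta^{-1}$ preserves $t$.

*The isotopy at a saddle.* Here $\lambda=\lambda'$ by Lemma 3. Let $\psi^r$ be the flow along the leaves of $W$ with $\dot s=1$. The map $k$ conjugates $\psi$ to $\psi'$. On the lifted wall put
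$$\theta_0=s,\qquad\theta_1=(t\circ\delta)/\lambda,\qquad\theta_\tau=(1-\tau)\theta_0+\tau\theta_1 .$$
The map $\delta$ preserves $s$. Along the leaves of the second wall we have
$$ds=\operatorname{Re}\frac{\lambda}{\lambda+c}\;d(t/\lambda).$$
Hence each $\theta_\tau$ has derivative in $[0.9,1.1]$ along $\psi$.

Consider the continuous function
$$\Delta=\theta_1\circ k^{-1}-\theta_1' .$$
It is $\mathbb Z^2$-invariant, because $\lambda=\lambda'$. It may be unbounded near the core, but its derivative along $\psi'$ has absolute value at most $1/5$.

We claim that the orbit segment
$$J(w')=\{\psi'^r(w'):\ |r|\le2|\Delta(w')|\}$$
is defined for $w'$ near the core, and tends to the core with $w'$.

Fix an arbitrarily small solid torus $T=\{|y|\le\rho\}\subset W'$, and let $Q=\max_{\partial T}|\Delta|$. Suppose that $w'\in T$ and $|\Delta(w')|>2Q$. As long as the segment remains in $T$, we have $|\Delta|\ge\frac35|\Delta(w')|>Q$ on it. So it cannot reach $\partial T$. If instead $|\Delta(w')|\le2Q$, the time is bounded by $4Q$, and the segment stays in $T$ once $w'$ is close enough to the invariant core. This proves the claim.

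For $w'=k(w)$ we have $\theta_\tau(w)-\theta'_\tau(w')=\tau\Delta(w')$. So there is a unique point $k_\tau(w)$ in the lifted segment $J(w')$ with
$$\theta'_\tau(k_\tau(w))=\theta_\tau(w).$$
This point depends continuously on $(\tau,w)$, and the construction is $\mathbb Z^2$-equivariant. The same construction applied to $k^{-1}$ gives the inverse, since $\theta_\tau$ is strictly increasing on orbits. The three properties follow.

*The isotopy at a hyperbolic point.* Put $I=v-\lambda u$. Then $(I,a,b)$ are coordinates on the lifted box, and the leaves are the sets $I=\text{const}$. The map $\delta$ sends $(I,0,b)$ to $(I,b,0)$.

The lift of $k$ induces a homeomorphism $\Phi$ of the $I$-plane, with $\Phi(I+1)=\Phi(I)+1$ and $\Phi(I+\lambda)=\Phi(I)+\lambda'$. Put
$$\kappa_0=\frac{\operatorname{Im}\lambda'}{\operatorname{Im}\lambda},\qquad \beta_0(I)=\operatorname{Im}\Phi(I)-\kappa_0\operatorname{Im}I,$$
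$$\kappa_1=\frac{\operatorname{Im}(1/\lambda')}{\operatorname{Im}(1/\lambda)},\qquad \beta_1(I)=\kappa_1\operatorname{Im}\frac I\lambda-\operatorname{Im}\frac{\Phi(I)}{\lambda'} .$$
Both $\beta_0$ and $\beta_1$ are periodic for the lattice $\mathbb Z+\lambda\mathbb Z$, hence bounded.

On the first wall $b=\operatorname{Im}I+s\operatorname{Im}\lambda$. Since $k$ preserves $s$, we get $k(I,b)=(\Phi(I),\kappa_0b+\beta_0(I))$. Thus $\kappa_0>0$, and so $\kappa_1>0$. Define
$$k_\tau(I,b)=\Big(\Phi(I),\ (1-\tau)\big(\kappa_0b+\beta_0(I)\big)+\tau\big(\kappa_1b+\beta_1(I)\big)\Big).$$
On the second wall $a=t\operatorname{Im}(1/\lambda)-\operatorname{Im}(I/\lambda)$, so $\delta'k_1\delta^{-1}$ preserves $t$. The other two properties are clear.

*The extension.* For each $A>0$, the function
$$\sigma(a,A)=\frac aA+\frac{1-e^{-a}+e^{a-A}-e^{-A}}{1-e^{-A}}$$
is an increasing homeomorphism $[0,A]\to[0,3]$. As $A\to\infty$, it behaves as follows.

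1. If $a\to a_0<\infty$, then $\sigma\to1-e^{-a_0}<1$.
2. If $A-a\to a_1<\infty$, then $\sigma\to2+e^{-a_1}>2$.
3. If $a\to\infty$ and $A-a\to\infty$, then $\sigma$ accumulates only in $[1,2]$.

Let $\chi:[0,3]\to[0,1]$ be continuous, equal to $0$ on $[0,1]$ and to $1$ on $[2,3]$. Define $K(\xi^a(w))=\xi'^{a'}(w')$, where
$$\sigma=\sigma(a,A(w)),\qquad w'=k_{\chi(\sigma)}(w),\qquad\sigma(a',A'(w'))=\sigma .$$
In the coordinates $(w,\sigma)$, the foliation is the product of the foliation of $W$ with an interval. So $K$ is a leaf preserving homeomorphism off the axes. It restricts to $k$ on the first wall and to $\delta'k_1\delta^{-1}$ on the second. The latter map preserves $y$, so it extends continuously to the core.

Now let a sequence of points converge to a point $p$ of the axes. Then $A\to\infty$ and $A'\to\infty$.

* If $p\ne0$ lies on $y=0$, we are in case 1. Then $a'\to a_0$, and eventually $w'=k(w)$, which converges. So the images converge.
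* If $p\ne0$ lies on $x=0$, we are in case 2. Then $A'-a'\to a_1$, and eventually $\delta'(w')=(\delta'k_1\delta^{-1})(\delta(w))$, which converges. So the images converge.
* If $p=0$, we are in case 3. This forces $a'\to\infty$ and $A'-a'\to\infty$, so the images tend to $0$.

Thus $K$ extends continuously to the axes. Its inverse has the same form, so $K$ is a box map. ∎

The next lemma is a variant of Rosas's construction at nodal corners [R2].

**Lemma 5.** *At a node, any two wall maps, one on each wall, extend to a common box map.*

*Proof.* By Lemma 3, $\lambda=\lambda'$. Put $r=b-\lambda a$.

The first wall map lifts to $(u,v)\mapsto(u,v+p)$, where $p$ is continuous, $\mathbb Z^2$-invariant and constant on leaves. The leaves of the wall are dense in the tori $r=\text{const}$. So $p=p(r)$, defined for $r\gg0$. Likewise, the second wall map lifts to $(u,v)\mapsto(u-p(r)/\lambda,v)$, with $p(r)$ defined for $r\ll0$.

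In both cases $r$ is sent to $j(r)=r+\operatorname{Im}p(r)$, which is increasing and tends to $\pm\infty$ with $r$. After shrinking these two half-lines, extend $p$ continuously to $\mathbb R$ so that $p(0)=0$ and $j$ is an increasing homeomorphism.

Use the first formula where $r\ge0$ and the second where $r\le0$. Both send $I=v-\lambda u$ to $I+p(\operatorname{Im}I)$, so leaves are preserved. The first formula fixes $x$ and preserves the region $|y|\le|x|^\lambda$. The second fixes $y$ and preserves the opposite region. Since $j(\pm\infty)=\pm\infty$, the map and its inverse extend continuously by the identity on the axes. ∎

## 5. Proof of Theorem A

For two maps $p,q$ from a subset of $\tilde X$ to $\tilde X'$, write $p\approx q$ if there is a modulus $\omega$ with the following property: for every $z$ of small size $\varepsilon$, the points $p(z)$ and $q(z)$ are joined by a leafwise path of size at most $\omega(\varepsilon)$.

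Let $D$ be an invariant component not in a dead chain. Call $D$ *matched* if there are a lifted fibre $H$ of $N_D$ and a lift $\varphi:H\to\tilde g(H)$ of a germ of homeomorphism between the fibres, such that $\varphi\approx\tilde h|_H$.

**Lemma 6.** *If $D$ is matched, there is a germ along $D^\circ$ of a leaf preserving homeomorphism $k_D:N_D\to N_{g(D)}$ covering $g|_{D^\circ}$. It has an equivariant lift $\tilde k_D\approx\tilde h$ which sends every lifted fibre $H_1$ into $\tilde g(H_1)$. In particular, it restricts to wall maps.*

*Proof.* Transport $\varphi$ by deck transformations, and by holonomy along paths in the lifted base and their images under $\tilde g$. The map $\tilde h$ is equivariant and takes small leafwise paths to small leafwise paths. So on every lifted fibre $H_1$ we obtain a germ $\varphi_1:H_1\to\tilde g(H_1)$ with $\varphi_1\approx\tilde h$.

By Lemma 2, applied to $\mathcal F'$, such a germ is *unique*. Hence the family of these germs is invariant under holonomy and under the deck group.

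Cover $D^\circ$ by finitely many compact contractible sets over which the foliation is a product near $D$. The germs then define $k_D$ on a neighbourhood of $D^\circ$, with a uniform modulus. Equivariance shows that $k_D$ acts as $g$ does, namely as the identity, on the group $\mathbb Z^2$ of each wall between pieces. On the attaching wall of a dead chain the same holds, because $k_D$ covers $g$ and the fibre class has infinite order in $\pi_1(X')$. ∎

**Lemma 7.** *Every branch $D$ is matched.*

*Proof.* The maps $h$ and $g$ agree on $H_1(X)$, which has the meridians of the branches as a basis. So they send $D$ to the same branch $D'$.

Near the circle $D^\circ$, the map $h$ is a homeomorphism between regular foliations. It sends a neighbourhood of this circle into the box $B'$ of $D'$. Let $P$ be a lift of the wall $N_D\setminus\mathcal D$. Then $\tilde h$ sends the part of $P$ of small size into one lift of $B'$. By equivariance, this lift is preserved by the stabilizer of $\tilde g(P)$. By (P), it is the lift containing $\tilde g(P)$.

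Let $\Sigma$ be the fibre over a point $o\in D^\circ$, with a lift $H\subset P$. Compose $h|_\Sigma$ with the projection along leaves onto a transversal at $h(o)$. Then compose with the holonomy along a path from $h(o)$ to $g(o)$ in the punctured disc $D'\setminus E'$. The result is a germ of homeomorphism between fibres, with a lift $\varphi\approx\tilde h|_H$ taking values in a fibre of $\tilde g(P)$. By adding turns around the puncture to the path, we make this fibre $\tilde g(H)$. ∎

**Lemma 8.** *Let $D$ be matched. Suppose that it meets a component $D_1$, not in a dead chain, at a saddle or a hyperbolic point. Then $D_1$ is matched, and some box map agrees with $k_D$ and $k_{D_1}$ on the two walls.*

*Proof.* Choose coordinates on corresponding lifted boxes in which $\tilde g$ is the identity. Then $\tilde k_D$ preserves $u$. Extend it by Lemma 4 to a lifted box map $\tilde K$. This map sends each fibre $H$ of the second wall into $\tilde g(H)$.

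A point $z\in H$ of small size is joined to $\delta^{-1}(z)$ by a trajectory of $\xi$ of small size. Hence, on $H$,
$$\tilde h\ \approx\ \tilde h\circ\delta^{-1}\ \approx\ \tilde k_D\circ\delta^{-1}\ \approx\ \tilde K .$$
So $D_1$ is matched. The uniqueness in the proof of Lemma 6 gives $K=k_{D_1}$ on the second wall. ∎

We now assemble $k$.

*Invariant components outside dead chains.* In each subtree of Lemma 1 choose a branch. It is matched by Lemma 7. Move outward from it using Lemmas 6 and 8. Since we move in a tree, each component is reached once, and no compatibility condition arises.

*Dead chains.* A wall map is given on the attaching wall. Extend it across each box by Lemma 4. Extend it across each annular block by holonomy transport over $g$. This is well defined, and gives a wall map on the next wall, because the inclusion of a wall in such a block is a homotopy equivalence off $\mathcal D$. On the last block both foliations are products over a disc, and holonomy transport again gives the extension.

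*Nodes.* Wall maps are now given on both walls of each nodal box. Fill the box by Lemma 5.

*Dicritical components.* On a dicritical block put $k=g$. It preserves the fibres, which lie in leaves. In an adjacent box the foliations are $dy=0$. The map already defined on the wall $|x|=1$ therefore has the form $(x,y)\mapsto(x,\varphi(y))$, with $\varphi$ orientation preserving. By the Schoenflies theorem, the germ $\varphi$ extends to a homeomorphism of the unit disc that is the identity near the boundary. Use the same formula on the whole box.

These maps agree on the walls. They form an orientation preserving, leaf preserving homeomorphism $k$ between neighbourhoods of $E$ and $E'$, with $k(E)=E'$. It descends to a topological equivalence at $(\mathbb C^2,0)$.

Every box at a singular point carries a wall map, so Lemma 3 gives part 1. On each invariant block, $k$ preserves both fibres and leaves, which gives part 2. ∎

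## 6. Proof of Theorem B

Let $h$ be the homeomorphism. We use the following result of Rosas [R2, Theorem 1.2 and §7]. If $h$ maps a nodal separator $S$ onto $S'$, preserving the Levi foliations, then $S$ and $S'$ are equisingular. At corresponding corners far enough along them, both have an equation $|y|=|x|^\lambda$ with the same $\lambda$. In these coordinates, $h$ acts on $H_1(S\setminus0)=\mathbb Z^2$ as $\pm\mathrm{id}$.

For such an $S$, put $e_S=(1,\lambda)\in H_1(S\setminus0;\mathbb R)$. For $p\in\mathcal N(S)$, let $m_p(S)>0$ be the value of the maximal ideal of $p$ under the monomial valuation with weights $(1,\lambda)$. Both definitions are compatible with further blow-ups, the weights being transformed accordingly.

For a branch $S$, let $e_S$ be the positive generator and $m_p(S)$ the usual multiplicity. By the theorems of Rosas and Zariski [Z], $h_*e_S=\pm e_{S'}$, and $S$ and $S'$ have the same multiplicities and proximities.

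It remains to show that, for any two members $S,T$ of the family, the number of points of $\mathcal N(S)\cap\mathcal N(T)$ is preserved. If the germ $S\cap T$ is not $\{0\}$, this number is infinite for both families.

Assume that $S\cap T=\{0\}$. Both germs are cones. The intersection number at $0$ of cones over cycles defines a bilinear pairing $\langle\ ,\ \rangle$ between $H_1(S\setminus0;\mathbb R)$ and $H_1(T\setminus0;\mathbb R)$. It is the cup product $H^2_S\times H^2_T\to H^4_{\{0\}}=\mathbb R$ in local cohomology, so $h$ preserves it.

If $\mathcal N(S)\ne\mathcal N(T)$, then
$$\langle e_S,e_T\rangle=\sum_{p\in\mathcal N(S)\cap\mathcal N(T)}m_p(S)\,m_p(T).\tag{1}$$
To see this, blow up until $S$ and $T$ pass through different points, with each nodal separator at a corner. For coprime $i,j>0$, the cone in a nodal separator over the class $(i,j)$ deforms, near its corner, to the branch $(z^i,z^j)$. The multiplicities of this branch at the preceding points are linear in $(i,j)$. So (1) follows from Noether's formula for branches and bilinearity.

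If $\mathcal N(S)=\mathcal N(T)$, both germs are nodal separators. The connected set $T\setminus0$ lies on one side of $S=\{|y|=|x|^\lambda\}$. Moving the exponent towards the other side deforms $S$, without meeting $T\setminus0$, into $S_\mu=\{|y|=|x|^\mu\}$.

Let $\mu\to\lambda$ through irrationals on that side. Then $S_\mu$ shares arbitrarily many points with $S$, and $m_p(S_\mu)\to m_p(S)$. Also $\langle e_{S_\mu},e_T\rangle\to\langle e_S,e_T\rangle$. Applying (1) to $S_\mu$ and $T$, we find that $\langle e_S,e_T\rangle$ is at least every partial sum of $\sum_p m_p(S)m_p(T)$.

Write $m_0,m_1,\dots$ for the successive multiplicities. In both cases, the number of common points is the number of integers $r\ge0$ such that
$$\sum_{j=0}^r m_j(S)\,m_j(T)\le|\langle e_S,e_T\rangle| .$$
This number is preserved by $h$. So the bijections $\mathcal N(S_i)\to\mathcal N(S_i')$ glue to the required one.

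For the converse, blow up corresponding points until the members of each family pass through distinct points. Arrange that the branches are transverse to the divisor at smooth points of it, and that the nodal separators have equations $|y|=|x|^\lambda$ at corners. Corresponding exponents agree, since the proximities determine their continued fractions [R2, §2]. The weighted dual trees are isomorphic. As in [R2, §3], the maps given by the identity in these local coordinates extend to a homeomorphism between plumbed neighbourhoods of the divisors. Blowing down gives the required homeomorphism. ∎

The distinctness assumption in the converse is needed. The germ $\{|y|=|x|^\lambda\}$ meets $\{|y|=|1+x||x|^\lambda\}$ outside the origin, but does not meet $\{|y|=2|x|^\lambda\}$ there. All three have the same infinitely near points.

An equivalence of foliations maps nodal separators to nodal separators [R2, Theorem 1.3]. So Theorem B has the following consequence, in which saddle-nodes are allowed.

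**Corollary.** *For every germ of holomorphic foliation at $(\mathbb C^2,0)$, the joint equisingularity class of all its convergent separatrices and nodal separators is a topological invariant.*
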